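\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathsf H}
\newcommand{\GG}{\mathsf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Send}{Send}
\DeclareMathOperator*{\argmin}{argmin}

\title{Communication Complexity of Minimizing\\ a Sum of Two Convex Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Methods with oracle complexity separation minimize a $\mu$-strongly convex sum $h+g$ on $\R^n$ using $O(\sqrt{L/\mu}\,\ln(1/\eps))$ gradients of the $L$-smooth summand $h$. We ask whether some other kind of access to the summands could do better, and show that it cannot. If $h$ and $g$ are held by two players with unlimited computing power, then every randomized protocol with expected relative error $\eps$ must exchange $\Omega(n\min\{n,\sqrt{L/\mu}\,\ln(1/\eps)\})$ bits, even for quadratic functions. There is no restriction on the content of the messages or on the number of rounds. A deterministic protocol attains this bound up to a constant factor whenever the second term in the minimum is the smaller one. We obtain similar tight bounds for smooth convex and for Lipschitz convex functions. For the latter class and inverse polynomial accuracy the complexity is $n^2$ up to logarithms, which closes the factor-$n$ gap left by Tsitsiklis and Luo in 1987. The main tool is an inequality for the Fourier coefficients of large subsets of the unitary group.
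\end{abstract}

\section{Introduction}

When an objective is a sum of two functions, one of them is often much more expensive to access than the other. Sliding methods \cite{Lan,LO,Iva,Kov} exploit this: the expensive summand is queried only as often as it would be on its own. Ivanova et al.\ \cite{Iva} develop this principle for several types of oracles, namely gradients, partial derivatives and stochastic gradients, and point to saving communication in distributed optimization as an important use of it. The optimality of such methods is justified by lower bounds for one fixed oracle \cite{NY}.

In these applications, however, the oracle is a design choice. Whoever holds a summand could report proximal points, sketches of the Hessian, or any other summary. So the basic question is how much \emph{information} has to pass between the summands, whatever its form. Tsitsiklis and Luo \cite{TL} posed this question in 1987. For convex functions of $n$ variables they proved a lower bound linear in $n$ and an upper bound quadratic in $n$, up to logarithms. This paper shows that the quadratic bound is the right one, and determines the dependence on the condition number and on the accuracy.

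Lower bounds that grow with the condition number have been proved for restricted algorithms. The bounds on communication rounds in \cite{AS,Sca} assume that iterates are built from earlier points by prescribed local operations. The bounds in \cite{HHY} concern linear-span methods with unbiased compression, and those in \cite{BHSW,Ker} concern the gradient and the value oracle.

Another line of work allows arbitrary messages. The bound of \cite{KA} is linear in $n$ and does not depend on the condition number. Quadratic bounds are known for one-round protocols and one-pass algorithms \cite{AS,DKS}, and for exact linear algebra over the rationals or finite fields \cite{VWW,SW}; see also \cite{Gha}. As far as we know, for interactive protocols and polynomially bounded accuracy and conditioning, no lower bound exceeded $n$ by more than logarithmic factors.

Section \ref{S:prob} defines the model and lists the results. Section \ref{S:main} gives a protocol and the main theorem, and Section \ref{S:appl} derives three consequences. The main theorem is proved in Section \ref{S:proof}, except for the inequality on the unitary group, which is proved in Section \ref{S:level}.

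\section{Problem Statement and Contributions}\label{S:prob}

We study the problem
\begin{equation}\label{eq:prob}
f^*=\min_{x\in\R^n}\{f(x):=h(x)+g(x)\}.
\end{equation}
Vector norms are Euclidean, and $\|\cdot\|_F$ is the Frobenius norm. The numbers $L\ge\mu>0$ and $\Delta>0$ are known, and $\kappa=L/\mu$.

\begin{assumption}\label{A1}
The function $f$ is $\mu$-strongly convex, and $f(0)-f^*\le\Delta$.
\end{assumption}
\begin{assumption}\label{A2}
The function $h$ is convex, its gradient is $L$-Lipschitz, and $\|\nabla h(0)\|\le\sqrt{L\Delta}$.
\end{assumption}
\begin{assumption}\label{A3}
The function $g$ is closed and convex. It may be non-smooth and may take the value $+\infty$.
\end{assumption}

The bound on $\nabla h(0)$ only fixes the scale of the first message. Player $\HH$ knows $h$ and player $\GG$ knows $g$. In a \emph{protocol} they send each other bits, in any order and in any number of rounds. Each bit is an arbitrary measurable function of the sender's input, the earlier bits and shared randomness. At the end $\GG$ outputs a point $\hat x$. The \emph{cost} of a protocol is the largest number of bits it can exchange. We write $\mathcal C(\eps,\delta)$ for the least cost of a protocol that guarantees
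\[
\PP\big(f(\hat x)-f^*\le\eps\Delta\big)\ge1-\delta
\]
under Assumptions \ref{A1}--\ref{A3}. The model covers gradient, coordinate, zeroth-order, proximal and second-order methods, with or without compression, as soon as their messages are written in bits.

Our results are as follows, for large enough $n$ and $\kappa$ and small enough $\eps$.
\begin{enumerate}
\item (Strongly convex setting.) We prove $\mathcal C(\eps,\delta)=\Omega\big(n\min\{n,\sqrt\kappa\ln\frac1{\eps+\delta}\}\big)$, and give a deterministic protocol of cost $O(n\sqrt\kappa\ln\frac1\eps)$.
\item (Smooth convex setting.) For absolute accuracy $\eps$ on a ball of radius $R$, the cost is $\Omega(n\min\{n,\sqrt{LR^2/\eps}\})$, and $O(n\sqrt{LR^2/\eps})$ bits suffice.
\item (Non-smooth setting.) For $M$-Lipschitz summands on that ball, the cost is $\Omega(n\min\{n,MR/\eps\})$, and $O(nMR/\eps)$ bits suffice.
\end{enumerate}

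The lower bounds are the main contribution. They show that, below the saturation level $n^2$, the best strategy is to exchange one $n$-dimensional vector per iteration of an accelerated method. For messages of $O(n)$ bits they recover the round bounds of \cite{AS} for two machines without any structural assumption.

The upper bounds are closer to existing work. Accelerated methods with few bits per coordinate are known for smooth summands \cite{LKQR} and for a single worker \cite{LKH}. Our protocol is deterministic and needs no smoothness of $g$, so it shows that the complexity separation of \cite{LO,Iva} also holds at the level of bits.

\section{Proposed Algorithmic Framework and Main Result}\label{S:main}

The protocol uses one primitive. Suppose both players know $u\in\R^n$ and one of them knows $v$. In $\Send(v;u,r)$ that player rounds $v-u$ to the lattice $(r/\sqrt n)\mathbb Z^n$ and transmits each integer coordinate $t$ by a prefix code of length $O(\ln(2+|t|))$. Both players then know a point within distance $r$ of $v$. By concavity of the logarithm this takes
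\begin{equation}\label{eq:send}
O\big(n\ln(2+\|v-u\|/r)\big)\quad\text{bits.}
\end{equation}

Algorithm \ref{alg} describes one phase. It combines acceleration by averaging and optimism \cite{JRGS} with quantization of running sums, a form of the error compensation used in \cite{LKH}. Each sum is predicted by linear extrapolation, and only the correction is sent.

\begin{algorithm}[ht]
\caption{One phase of quantized sliding}\label{alg}
\begin{algorithmic}[1]
\STATE \textbf{Input:} common $L,R,D$ and reference vectors $u,v$; a point $x_0$ known to $\GG$.
\STATE Set $N=\lceil4\sqrt{LR^2/D}\,\rceil$, $\lambda=8L/N$, $r=R/\sqrt N$, $r'=LR/N^{3/2}$.
\STATE $\GG$: $y_0=\Send(x_0;u,r/N)$. \quad $\HH$: $p_0=\nabla h(y_0)$, $\hat p_0=\Send(p_0;v,r')$.
\STATE Set $s_0=Nx_0$, $\hat s_0=Ny_0$, $\hat s_{-1}=(N-1)y_0$, $t_0=\hat t_0=0$, $\hat t_{-1}=-\hat p_0$.
\FOR{$k=1,\dots,N$}
\STATE Both: $m_k=2\hat t_{k-1}-\hat t_{k-2}$.
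\STATE $\GG$: $w_k=\argmin_w\{\langle m_k,w\rangle+kg(w)+\frac\lambda2\|w-x_0\|^2\}$, $s_k=s_{k-1}+w_k$,
\STATE \phantom{$\GG$:} $\hat s_k=\Send(s_k;2\hat s_{k-1}-\hat s_{k-2},r)$.
\STATE $\HH$: $y_k=\hat s_k/(N+k)$, $p_k=\nabla h(y_k)$, $t_k=t_{k-1}+p_k$, $\hat t_k=\Send(t_k;m_k,r')$.
\ENDFOR
\STATE \textbf{Output} (known to $\GG$): $x_N=s_N/(2N)$.
\end{algorithmic}
\end{algorithm}

Under Assumptions \ref{A1}--\ref{A3} we restart this phase with $D=(3/4)^l\Delta$ and $R=\sqrt{2D/\mu}$ for $l=0,1,\dots$. The first phase has $x_0=u=v=0$. Each later phase starts from the previous output and takes the previous $y_0,\hat p_0$ as $u,v$.

\begin{theorem}\label{T:main}
There are absolute constants $c,\eps_0,\kappa_0,n_0>0$ such that, for $n\ge n_0$, $\kappa\ge\kappa_0$, $0<\eps\le\eps_0$ and $0\le\delta\le1/3$:

a) $\displaystyle\mathcal C(\eps,\delta)\ge c\,n\min\Big\{n,\ \sqrt\kappa\,\ln\frac1{\eps+\delta}\Big\}$. This holds even if $h$ and $g$ are both convex quadratic functions with $L$-Lipschitz gradients.

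b) The restarted Algorithm \ref{alg} gives $\mathcal C(\eps,0)=O(n\sqrt\kappa\,\ln\frac1\eps)$. It evaluates $\nabla h$ only $O(\sqrt\kappa\,\ln\frac1\eps)$ times.
\end{theorem}

By Markov's inequality, a protocol with $\E f(\hat x)-f^*\le\eps\Delta$ achieves the pair $(\sqrt\eps,\sqrt\eps)$. Thus, for $\eps\le\eps_0^2$ and $\sqrt\kappa\ln\frac1\eps\le n$, the complexity is
\[
\Theta\big(n\sqrt\kappa\,\ln(1/\eps)\big)
\]
both for deterministic protocols and for randomized protocols with expected error $\eps\Delta$.

Here is the idea of part a). The players hold independent random unitary matrices $U$ and $V$, and the minimizer is proportional to $\sum_jq^{|j|}W^jb$, where $W=V^*U$ and $1-q\approx\kappa^{-1/2}$. The vector $W^jb$ splits into $j$ orthogonal components of nearly equal size, one for each hook-shaped representation of the unitary group. Half of these hooks have a column of length at least $j/2$. Such a component is antisymmetric in many directions, so it averages to zero when $W$ is known on a subspace of much smaller dimension and is uniformly random elsewhere.

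We prove that it nearly averages to zero also when the players have exchanged \emph{any} $o(nj)$ bits. The reason is that the wedge product with a unit vector has norm at most one, whatever the degree. This saves a factor of order $\sqrt{i!}$, for a column of length $i$, over the usual hypercontractive estimate. A cheap protocol therefore misses a constant fraction of each of the vectors $W^jb$ with $j\approx\sqrt\kappa\ln(1/\eps)$.

\section{Applications}\label{S:appl}

Throughout this section $n$ and $\kappa$ are larger than suitable absolute constants. The proofs use the instances and lemmas of Section \ref{S:proof}.

\subsection{Arbitrary Oracles}

By an oracle for $h$ we now mean any rule that maps a query and the function $h$ to an answer, possibly at random. Let $N_h$ and $N_g$ be the worst-case numbers of calls made by a method that solves \eqref{eq:prob} with parameters $(\eps,\delta)$ as in Theorem \ref{T:main}. Denote the lower bound in part a) of that theorem by $\mathcal L$.

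\begin{corollary}
a) If the method knows $g$ completely, and a query to the oracle for $h$ together with its answer takes at most $B$ bits, then $N_h\ge\mathcal L/B$.

b) If both summands are accessed through oracles whose answers take at most $B$ bits, then $N_h+N_g\ge\mathcal L/B$, however long the queries are.
\end{corollary}
\begin{proof}
In a), $\GG$ runs the method and $\HH$ acts as the oracle. In b), both players run it with shared randomness, and the owner of the queried summand announces each answer.
\end{proof}

Hence no oracle that exchanges $O(n)$ numbers per call can improve the number of calls for $h$ obtained in \cite{Iva} by more than the word length, as long as $\sqrt\kappa\ln\frac1\eps\le n$ and $\delta\le\eps$. In the same range, oracles that return a single number, such as values or partial derivatives, must be called $\Omega(n\sqrt\kappa\ln\frac1\eps)$ times, again up to the word length.

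\subsection{Smooth and Non-Smooth Convex Problems}

Now $h$ and $g$ are convex, the minimum is taken over the ball $\|x\|\le R$, and $\GG$ must output a point of this ball with absolute error at most $\eps$, with probability at least $2/3$.

\begin{corollary}\label{C:convex}
Consider one of the following classes.

a) Both summands have $L$-Lipschitz gradients, of norm at most $LR$ at the origin. Put $N_\eps=\sqrt{LR^2/\eps}$.

b) Both summands are $M$-Lipschitz on the ball. Put $N_\eps=MR/\eps$.

\noindent If $N_\eps$ exceeds an absolute constant, then every protocol has cost $\Omega(n\min\{n,N_\eps\})$, and there is a deterministic protocol of cost $O(nN_\eps)$.
\end{corollary}
\begin{proof}
For the lower bounds take the instances \eqref{eq:inst} with $\Gamma\le\Delta$, where $\Delta=T/\sqrt{\omega_0}$ as in Lemma \ref{L:lower}b). Their minimizers lie in the ball of radius $R_0=\sqrt{2\Delta/\mu_T}=\Theta(T^{3/2})$. By strong convexity and that lemma, accuracy $\eps_T=\omega_0\Delta/9=\Theta(T)$ costs $\Omega(nT)$ bits. The summands are $3$-smooth and $R_0^2/\eps_T=\Theta(T^2)$. Rescaling, with $T$ a small multiple of $\min\{n,N_\eps\}$, gives a).

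For b), replace the terms $\frac12\|y-Ux\|^2$ and $\frac12\|y-Vx\|^2$ by $\chi(\|y-Ux\|)$ and $\chi(\|y-Vx\|)$. Here $\chi(t)=t^2/2$ for $t\le2\sqrt\Delta$, and $\chi$ continues linearly with the same slope. By \eqref{eq:energy} both residuals at the minimizer are at most $\sqrt{2\Delta}$, so the minimizer does not change. Strong convexity is preserved. The new summands are $M_0$-Lipschitz on the ball with $M_0=O(\sqrt T)$, and $M_0R_0/\eps_T=O(T)$. Rescale as before.

For the upper bounds add the indicator of the ball to $g$, start at $0$, and apply Lemma \ref{L:phase} repeatedly with radius $2R$ and $u=v=0$. In a), the error bound $D$ starts at $2LR^2$, and a phase multiplies it by $3/4$ at cost $O(n\sqrt{LR^2/D})$.

In b), $D$ starts at $2MR$. Extend $h$ to an $M$-Lipschitz convex function on $\R^n$, and in each phase replace it by its Moreau envelope with smoothness constant $10M^2/D$. This lowers $h$ by at most $D/20$. A phase run with error bound $1.05D$ then leaves a true error of at most $0.9D$, at cost $O(nMR/D)$. In both cases the costs form a geometric series.
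\end{proof}

For $\eps\le MR/n$, part b) gives $\Omega(n^2)$. The center-of-gravity protocol of Tsitsiklis and Luo \cite{TL} uses $O(n^2\ln^2(nMR/\eps))$ bits. So the complexity of their problem is $n^2$ up to logarithms at every such inverse polynomial accuracy. (They work on a cube, which changes $\eps$ only by a power of $n$.)

\subsection{Least Squares in a Data Stream}

\begin{corollary}
Suppose an algorithm reads the rows of a problem $\min_x\|Ax-b\|^2$ in $p$ passes and keeps $s$ bits of memory between rows. Suppose that, whenever $A$ has $n$ columns and $O(n)$ rows and $A^\top A$ has condition number at most $\kappa$, it returns with probability at least $2/3$ a point with $\|A(\hat x-x^*)\|^2\le\eps_0\|Ax^*\|^2$. Then $ps=\Omega(n\min\{n,\sqrt\kappa\})$.
\end{corollary}
\begin{proof}
Up to a constant, \eqref{eq:inst} is a least squares objective with condition number at most $16T^2+1$, and half the squared norm of its fitted vector is $\Gamma$. Put the rows of $h$ first. Passing the memory back and forth gives a protocol of cost at most $2ps$. Apply Lemma \ref{L:lower}b), recalling that $\eps_0=\omega_0/9$.
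\end{proof}

\section{Proof of the Main Result}\label{S:proof}

We prove Theorem \ref{T:main} in five steps:
\begin{enumerate}
\item Constructing the hard instances.
\item Constructing a test vector that is correlated with the minimizer.
\item Showing that the output of a cheap protocol is almost uncorrelated with it.
\item Deducing the lower bound.
\item Analyzing Algorithm \ref{alg}.
\end{enumerate}

Let $d=\lfloor n/4\rfloor$ and let $\mathrm U(d)$ be the unitary group with its Haar probability measure. On $\C^d$ we put $\langle x,y\rangle=x^*y$. For a partition $\nu$ with at most $d$ parts, $\rho_\nu$ denotes the corresponding irreducible unitary representation. It is contained in the $|\nu|$-th tensor power of $\C^d$ and extends polynomially to all matrices. We write $\dot\rho_\nu(X)=\frac{d}{ds}\rho_\nu(I+sX)|_{s=0}$, so that $\|\dot\rho_\nu(X)\|_{\rm op}\le|\nu|\,\|X\|_{\rm op}$ and $\dot\rho_\nu(X^*)=\dot\rho_\nu(X)^*$. The hook $(a,1^i)$ has one part equal to $a$, followed by $i$ parts equal to $1$. We use these textbook facts \cite{FH,Mac}.
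\begin{itemize}
\item[(F1)] Matrix entries of different $\rho_\nu$ are orthogonal in $L^2(\mathrm U(d))$, and $\E|\tr(X\rho_\nu(U))|^2=\|X\|_F^2/\dim\rho_\nu$.
\item[(F2)] $\tr W^j=\sum_{i=0}^{\min\{j,d\}-1}(-1)^i\tr\rho_{(j-i,1^i)}(W)$ for $j\ge1$. In particular, $\E|\tr W^j|^2\le d$.
\item[(F3)] For the matrix units $E_{sl}$, $\sum_{s,l}\dot\rho_\nu(E_{sl})\dot\rho_\nu(E_{ls})=\sum_t\nu_t(\nu_t+d+1-2t)\,I$.
\item[(F4)] (Pieri's rule.) For $1\le i<d$ and $a\ge1$, $\Lambda^i\otimes\Sym^a=\rho_{(a,1^i)}\oplus\rho_{(a+1,1^{i-1})}$. Every $\rho_\nu$ contained in $\Lambda^{i+1}\otimes(\C^d)^{\otimes l}$ has at least $i+1$ parts. For $m\le d$, the multiplicity of $\rho_\nu$ in $(\Sym^a)^{\otimes m}$ is the dimension of a weight space of $\rho_\nu$, and hence is at most $\dim\rho_\nu$.
\end{itemize}

\medskip\noindent\textbf{Step 1.}
Fix $2\le T\le d/2$ and put
\[
q=1-\frac1T,\qquad\mu_T=q^{1/2}+q^{-1/2}-2\in\Big[\frac1{4T^2},\frac2{T^2}\Big],\qquad\gamma=T\sqrt q\in[T/2,T].
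\]
Let $b$ be the first basis vector of $\C^d$. For $U,V\in\mathrm U(d)$ and $(x,y)\in\C^d\times\C^d=\R^{4d}$ define
\begin{equation}\label{eq:inst}
h=\tfrac12\|y-Ux\|^2,\qquad g=\tfrac12\|y-Vx\|^2+\tfrac{\mu_T}2(\|x\|^2+\|y\|^2)-\operatorname{Re}\langle b,x\rangle.
\end{equation}
The remaining $n-4d$ coordinates enter only the term with $\mu_T$. Both functions are convex and $3$-smooth, $g$ is $\mu_T$-strongly convex, and $\nabla h(0)=0$.

The minimizer satisfies $(2+\mu_T)y^*=(U+V)x^*$ and $(2+\mu_T)x^*-(U+V)^*y^*=b$. With $W=V^*U$ this gives $(q+q^{-1}-W-W^*)x^*=(2+\mu_T)b$. The expansion of the Poisson kernel yields
\begin{equation}\label{eq:sol}
x^*=\gamma\sum_{j\in\mathbb Z}q^{|j|}W^jb.
\end{equation}
Let $\Gamma=f(0)-f^*$. As for every quadratic function,
\begin{equation}\label{eq:energy}
\Gamma=\tfrac12\langle b,x^*\rangle=\tfrac12\|y^*-Ux^*\|^2+\tfrac12\|y^*-Vx^*\|^2+\tfrac{\mu_T}2(\|x^*\|^2+\|y^*\|^2).
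\end{equation}

From now on $U$ and $V$ are independent and Haar distributed, so $W$ is Haar distributed too. Since $e^{\mathrm i\theta}W$ has the same law as $W$, functions that are homogeneous of different degrees in this phase are orthogonal. By invariance under conjugation and (F2), for $j\ne0$,
\[
\E|\langle b,W^jb\rangle|^2=\frac{\E|\tr W^j|^2+d}{d(d+1)}\le\frac2d.
\]
Hence $\E\Gamma^2\le\frac{\gamma^2}4\big(1+\frac4d\sum_{j\ge1}q^{2j}\big)\le\frac{T^2}4\big(1+\frac{4T}d\big)$. We record the result.

\begin{lemma}\label{L:inst}
The minimizer of \eqref{eq:inst} satisfies \eqref{eq:sol} and $\frac{\mu_T}2\|x^*\|^2\le\Gamma$, and $\E\Gamma^2\le T^2$.
\end{lemma}

\medskip\noindent\textbf{Step 2.}
For $0\le i<j\le d/2$ write $\rho_{j,i}=\rho_{(j-i,1^i)}$. Define $\phi_{j,i}(W)\in\C^d$ by
\begin{equation}\label{eq:phi}
\langle u,\phi_{j,i}(W)\rangle=\frac{(-1)^i}j\tr\big(\dot\rho_{j,i}(bu^*)\,\rho_{j,i}(W)\big)\qquad\text{for all }u\in\C^d.
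\end{equation}
Replace $W$ by $(I+sbu^*)W$ in (F2) and differentiate at $s=0$. This shows that
\[
W^jb=\sum_{i=0}^{j-1}\phi_{j,i}(W).
\]
By (F1) the functions $\phi_{j,i}$ are pairwise orthogonal, and
\[
\E\|\phi_{j,i}\|^2=\frac1{j^2\dim\rho_{j,i}}\sum_l\|\dot\rho_{j,i}(E_{1l})\|_F^2.
\]
The last sum does not change if the index $1$ is replaced by another one. So it equals $1/d$ times the trace of the operator in (F3). For the hook $(j-i,1^i)$ the scalar in (F3) is $j(d+j-2i-1)$. Therefore
\[
\E\|\phi_{j,i}\|^2=\frac{d+j-2i-1}{jd}\ge\frac1{2j}.
\]
For an integer $2\le k\le d/4$ define the test vector
\[
\psi_k(W)=\sum_{j=k}^{2k-1}\ \sum_{j/2\le i<j}\phi_{j,i}(W).
\]
Each inner sum has $\lfloor j/2\rfloor\ge j/3$ terms, so its mean squared norm lies in $[1/6,1]$. It is orthogonal to $W^{j'}b$ for every integer $j'\ne j$. Together with \eqref{eq:sol} this proves the next lemma.

\begin{lemma}\label{L:test}
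We have $\E\|\psi_k\|^2\le k$ and $\E\langle x^*,\psi_k\rangle\ge\gamma kq^{2k}/6$.
\end{lemma}

\medskip\noindent\textbf{Step 3.}
For a set $\cA\subset\mathrm U(d)$ of positive measure and a representation $\rho$, put $\rho(\cA)=\E[\rho(U)\mid U\in\cA]$. The following theorem is proved in Section \ref{S:level}.

\begin{theorem}\label{T:level}
There is an absolute constant $K\ge1$ such that, for all integers $d\ge8$, $1\le i\le d/4$, $a\ge1$ and $1\le m\le d$, and every set $\cA$ of positive measure,
\[
\|\rho_{(a,1^i)}(\cA)\|_F^2\le\PP(\cA)^{-1/m}\;8^a\Big(\frac{K(i+m)}d\Big)^i.
\]
\end{theorem}

Put $\eta=2^{-17}/K$ and let $8\le k\le\eta d$. Consider a protocol of cost at most $\eta dk$ whose output $\hat x\in\C^d$ is determined by the transcript and the shared randomness. Fix the randomness. The transcripts then partition $\mathrm U(d)\times\mathrm U(d)$ into at most $2^{\eta dk}$ product sets $\cA\times\cB$, and $\hat x$ is constant on each of them. Call such a set \emph{large} if its measure is at least $2^{-2\eta dk}$.

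Take a large set and a pair $(j,i)$ that occurs in $\psi_k$. Then $k/2\le i\le2\eta d$ and $a=j-i\le i$. Choose $m=\lceil\eta d\rceil\le2\eta d$, so that $\PP(\cA)^{-1/m}\le4^k\le16^i$. Theorem \ref{T:level} gives
\[
\|\rho_{j,i}(\cA)\|_F^2\le(512K\eta)^i=256^{-i}\le16^{-k},
\]
and the same bound holds for $\cB$. On $\cA\times\cB$ the matrices $U$ and $V$ are still independent, and $\rho_{j,i}(W)=\rho_{j,i}(V)^*\rho_{j,i}(U)$. Thus \eqref{eq:phi} implies
\[
\big|\E[\langle\hat x,\phi_{j,i}\rangle\mid\cA\times\cB]\big|
=\frac1j\big|\tr\big(\dot\rho_{j,i}(b\hat x^*)\,\rho_{j,i}(\cB)^*\rho_{j,i}(\cA)\big)\big|\le16^{-k}\|\hat x\|.
\]
There are at most $k^2$ pairs $(j,i)$.

The sets that are not large have total measure at most $2^{-\eta dk}\le2^{-k^2}$. By the Cauchy--Schwarz inequality and Lemma \ref{L:test}, they contribute at most $\sqrt k\,2^{-k^2/2}\sup\|\hat x\|$ to $|\E\langle\hat x,\psi_k\rangle|$. Finally, $k^216^{-k}+\sqrt k\,2^{-k^2/2}\le2^{-k}$ for $k\ge8$. Averaging over the randomness, we obtain the following.

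\begin{lemma}\label{L:orth}
Let $8\le k\le\eta d$. If both players know $\hat x$ after a protocol of cost at most $\eta dk$, in the sense above, then $|\E\langle\hat x,\psi_k\rangle|\le2^{-k}\sup\|\hat x\|$.
\end{lemma}

\medskip\noindent\textbf{Step 4.}
Put $\omega_0=e^{-64}$, and let $T_0\ge64$ be a sufficiently large absolute constant.

\begin{lemma}\label{L:lower}
Let $T\ge T_0$, and consider a protocol for the instances \eqref{eq:inst} in which $\GG$ outputs $\tilde x\in\C^d$.

a) Let $0<\omega\le\omega_0$, $T\ln\frac1\omega\le32\eta d$ and $\Delta=T/\sqrt\omega$. Suppose that, on every instance with $\Gamma\le\Delta$, we have $\frac{\mu_T}2\|\tilde x-x^*\|^2\le\omega\Delta$ with probability at least $1-\omega$. Then the cost is at least $\frac\eta{128}\,dT\ln\frac1\omega$.

b) Let $T\le\eta d/2$ and $\Delta=T/\sqrt{\omega_0}$. Suppose that, on every instance with $\Gamma\le\Delta$, we have $\frac{\mu_T}2\|\tilde x-x^*\|^2\le\omega_0\Delta/9$ with probability at least $2/3$. Then the cost is $\Omega(dT)$.
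\end{lemma}
\begin{proof}
a) Let $k=\lfloor\frac T{32}\ln\frac1\omega\rfloor$. Then $T\le\frac T{64}\ln\frac1\omega\le k\le\eta d$. Suppose, for contradiction, that the cost is at most $\eta dk/2$. Put
\[
R_0=\sqrt{2\Delta/\mu_T}\le\sqrt8\,T^{3/2}\omega^{-1/4}.
\]
Let $\GG$ project $\tilde x$ onto the ball of radius $R_0$, obtaining $\bar x$, and announce $\hat x=\Send(\bar x;0,\sqrt\omega R_0)$. By \eqref{eq:send} this adds $O(d\ln\frac1\omega)=O(dk/T)$ bits, which is at most $\eta dk/2$ for large $T_0$. So Lemma \ref{L:orth} applies, with $\|\hat x\|\le2R_0$.

If $\Gamma\le\Delta$, then $x^*$ lies in the ball. In this case $\|\bar x-x^*\|^2$ is at most $\omega R_0^2$ when the protocol succeeds, and at most $4R_0^2$ when it fails. If $\Gamma>\Delta$, then
\[
\|\bar x-x^*\|^2\le8\Gamma/\mu_T\le4R_0^2\,\Gamma^2/\Delta^2,
\]
and $\E\Gamma^2/\Delta^2\le\omega$ by Lemma \ref{L:inst}. Hence $\E\|\bar x-x^*\|^2\le9\omega R_0^2$, and $(\E\|\hat x-x^*\|^2)^{1/2}\le4\sqrt\omega R_0$.

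Since $k\ge\ln\frac1\omega$, we have $2^{-k}\le\sqrt\omega$. Lemmas \ref{L:test} and \ref{L:orth} now give
\[
\frac{\gamma kq^{2k}}6\le|\E\langle x^*-\hat x,\psi_k\rangle|+|\E\langle\hat x,\psi_k\rangle|
\le4\sqrt{\omega k}\,R_0+2\sqrt\omega R_0\le17\,T^{3/2}\sqrt k\,\omega^{1/4}.
\]
On the other hand, $q^{2k}\ge e^{-4k/T}\ge\omega^{1/8}$, $\gamma\ge T/2$ and $k\ge T$. So the left-hand side is at least $\frac1{12}T^{3/2}\sqrt k\,\omega^{1/8}$. This forces $\omega^{1/8}\ge1/204$, whereas $\omega^{1/8}\le e^{-8}$.

b) Let $\sigma$ be defined by $\frac{\mu_T}2\sigma^2=\omega_0\Delta/9$. Repeat the protocol a large constant number of times. With probability at least $1-\omega_0$, more than half of the outputs are within $\sigma$ of $x^*$. Let $\GG$ select an output that is within $2\sigma$ of more than half of the outputs. It is then within $3\sigma$ of $x^*$, and part a) applies with $\omega=\omega_0$.
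\end{proof}

We can now prove Theorem \ref{T:main}a), with $\eps_0=\omega_0/9$. If $12T^2\le\kappa$, then rescaling the argument and the values turns the instances \eqref{eq:inst} with $\Gamma\le T/\sqrt\omega$ into instances that satisfy Assumptions \ref{A1}--\ref{A3} with the given $L,\mu,\Delta$. By strong convexity, a guarantee on the objective implies the guarantee on the distance required in Lemma \ref{L:lower}.

Suppose first that $\eps+\delta\le\omega_0$. For large $n_0$ and $\kappa_0$, continuity allows us to choose $T\in[T_0,\sqrt{\kappa/12}]$ and $\omega\in[\eps+\delta,\omega_0]$ with
\[
T\ln\frac1\omega=\min\Big\{32\eta d,\ \sqrt{\kappa/12}\,\ln\frac1{\eps+\delta}\Big\}.
\]
Lemma \ref{L:lower}a) gives the claim. If $\eps+\delta>\omega_0$, then $\ln\frac1{\eps+\delta}<64$, and the claim follows from Lemma \ref{L:lower}b) with $T=\min\{\eta d/2,\sqrt{\kappa/12}\}$.

\medskip\noindent\textbf{Step 5.}
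In this step $x^*\in\R^n$ is a minimizer of $f$, and the notation is that of Algorithm \ref{alg}.

\begin{lemma}\label{L:phase}
Let $h$ be convex with $L$-Lipschitz gradient, and let $g$ be closed and convex. Assume that
\[
f(x_0)-f^*\le D\le LR^2,\quad\|x_0-x^*\|\le R,\quad\|x_0-u\|=O(R),\quad\|\nabla h(u)-v\|=O(LR).
\]
Then Algorithm \ref{alg} returns $x_N$ with $f(x_N)-f^*\le\frac34D$ and exchanges $O(nN)$ bits.
\end{lemma}
\begin{proof}
Put $A_k=N+k$, $x_k=s_k/A_k$, $w_0=x_0$, $s_{-1}=(N-1)x_0$ and $t_{-1}=-p_0$. For all $k\ge-1$ we have $\|\hat s_k-s_k\|\le r$ and $\|\hat t_k-t_k\|\le r'$. Hence
\begin{equation}\label{eq:xi}
\|x_k-y_k\|\le r/A_k\quad(k\ge0),\qquad\xi_k:=\|t_k-m_k\|\le\|p_k-p_{k-1}\|+3r'\quad(k\ge1).
\end{equation}

Let $\Phi_k(w)=\langle t_k,w\rangle+kg(w)+\frac\lambda2\|w-x_0\|^2$, and let $z_k$ be its minimizer, with $z_0=x_0$. The point $w_k$ minimizes $\Phi_k+\langle m_k-t_k,\cdot\rangle$. Strong convexity gives
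\[
\|w_k-z_k\|\le\frac{\xi_k}\lambda,\qquad\Phi_k(w_k)\le\Phi_k(z_k)+\frac{\xi_k^2}{2\lambda},
\]
and also
\[
\Phi_k(w_k)\ge\Phi_{k-1}(z_{k-1})+\tfrac\lambda2\|w_k-z_{k-1}\|^2+\langle p_k,w_k\rangle+g(w_k).
\]
Summing over $k=1,\dots,N$ and using $\Phi_N(z_N)\le\Phi_N(x^*)$, we get
\begin{equation}\label{eq:regret}
\sum_k\big[\langle p_k,w_k-x^*\rangle+g(w_k)-g(x^*)\big]+\frac\lambda2\sum_k\|w_k-z_{k-1}\|^2\le\frac{\lambda R^2}2+\frac1{2\lambda}\sum_k\xi_k^2.
\end{equation}

Let $\ell_k(x)=h(y_k)+\langle p_k,x-y_k\rangle$. Smoothness and convexity give $\ell_k(y_{k-1})\le h(y_{k-1})-\frac1{2L}\|p_k-p_{k-1}\|^2$. By Young's inequality,
\[
\ell_k(x_{k-1})\le\ell_{k-1}(x_{k-1})-\tfrac1{4L}\|p_k-p_{k-1}\|^2+L\|x_{k-1}-y_{k-1}\|^2.
\]
Insert this into $A_k\ell_k(x_k)=A_{k-1}\ell_k(x_{k-1})+\ell_k(w_k)$ and sum. Using \eqref{eq:xi}, $\ell_0\le h$, and $h(x_N)\le\ell_N(x_N)+\frac L2\|x_N-y_N\|^2$, we obtain
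\[
2Nh(x_N)\le Nh(x_0)+\sum_k\ell_k(w_k)-\frac N{4L}\sum_k\|p_k-p_{k-1}\|^2+2Lr^2.
\]
Moreover, $2Ng(x_N)\le Ng(x_0)+\sum_kg(w_k)$ and $\ell_k(w_k)\le h(x^*)+\langle p_k,w_k-x^*\rangle$. Combine these inequalities with \eqref{eq:regret} and $\xi_k^2\le2\|p_k-p_{k-1}\|^2+18r'^2$. With the values of $\lambda,r,r'$ this yields
\[
2N(f(x_N)-f^*)+\frac N{8L}\sum_k\|p_k-p_{k-1}\|^2+\frac{4L}N\sum_k\|w_k-z_{k-1}\|^2\le ND+\frac{8LR^2}N\le\frac32ND.
\]
The bound on $f(x_N)-f^*$ follows.

Since $ND\le25LR^2/N$, the same inequality shows that $\sum_k\xi_k^2=O(Nr'^2)$ and $\sum_k\|w_k-z_{k-1}\|^2=O(Nr^2)$. Because $r'/\lambda=r/8$, it follows that $\sum_k\|w_k-w_{k-1}\|^2=O(Nr^2)$. In iteration $k$ the two transmitted corrections have norms at most $\|w_k-w_{k-1}\|+3r$ and $\xi_k$. By \eqref{eq:send} and the Cauchy--Schwarz inequality, the loop takes $O(nN)$ bits. Line 3 takes $O(n\ln N)$ bits.
\end{proof}

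In the restarted protocol, Assumption \ref{A1} gives $\|x_0-x^*\|\le\sqrt{2D/\mu}=R$ in each phase, and $LR^2/D=2\kappa$. The conditions on $u$ and $v$ hold by Assumption \ref{A2} in the first phase and by construction afterwards. Thus $O(\ln\frac1\eps)$ phases with $N=O(\sqrt\kappa)$ suffice. This proves part b) and completes the proof of Theorem \ref{T:main}.

\section{Proof of Theorem \ref{T:level}}\label{S:level}

Bounding the Fourier weight of a large set by H\"older's inequality and a moment estimate is a standard method in communication complexity \cite{GKKRW,KR}, and inequalities of this type on compact groups appear in \cite{EKLM}. Estimates that depend only on the degree would let us treat sets of measure $e^{-O(d)}$. We need sets of measure $e^{-\Omega(di)}$, so we treat the row and the column of the hook separately. Below, $\|\cdot\|_{L^p}$ is the norm of a random variable.

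\begin{lemma}\label{L:sym}
For $1\le m\le d$ and every matrix $Z$, the function $F(U)=\tr(Z^*\Sym^aU)$ satisfies $\|F\|_{L^{2m}}\le\|Z\|_F$.
\end{lemma}
\begin{proof}
We have $F^m=\tr\big((Z^{\otimes m})^*(\Sym^aU)^{\otimes m}\big)$. Decompose $(\Sym^a)^{\otimes m}$ into irreducible blocks, with $\rho_\nu$ occurring $m_\nu$ times. Then $F^m=\sum_\nu\tr(Y_\nu^*\rho_\nu(U))$, where $Y_\nu$ is the sum of the $m_\nu$ corresponding diagonal blocks $Y_{\nu,l}$ of $Z^{\otimes m}$. By (F1), the Cauchy--Schwarz inequality and (F4),
\[
\E|F|^{2m}=\sum_\nu\frac{\|Y_\nu\|_F^2}{\dim\rho_\nu}\le\sum_\nu\frac{m_\nu}{\dim\rho_\nu}\sum_l\|Y_{\nu,l}\|_F^2\le\|Z\|_F^{2m}.\qedhere
\]
\end{proof}

Give $\Lambda^t=\Lambda^t\C^d$ the inner product in which wedge products of basis vectors are orthonormal. Let $c(u):\Lambda^t\to\Lambda^{t-1}$ be the adjoint of $\zeta\mapsto u\wedge\zeta$. Then
\begin{equation}\label{eq:pauli}
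\|c(u)\|_{\rm op}\le\|u\|,\qquad\sum_lc(v_l)^*c(v_l)\preceq tI\quad\text{for every orthonormal family }(v_l).
\end{equation}
Both facts are immediate in a basis that contains $u/\|u\|$, respectively the vectors $v_l$. It is essential that the first bound does not grow with $t$.

We also use concentration on the unitary group \cite[Theorem 5.17]{Mec}. If $N\ge4$ and $G:\mathrm U(N)\to\R$ is $1$-Lipschitz in the Frobenius norm, then $\PP(G\ge\E G+s)\le e^{-Ns^2/48}$ for $s>0$.

\begin{lemma}\label{L:wedge}
Let $E\subset\C^d$ be a subspace of dimension $N\ge d/2\ge4$. Let $(u_j)_{j\in J}$ be some of the vectors of a Haar random orthonormal basis of $E$. Let $\zeta_j\in\mathcal H\otimes\Lambda^t$ be fixed, where $\mathcal H$ is a finite-dimensional Hilbert space. Then $Y=\sum_{j\in J}c(u_j)\zeta_j$ satisfies
\[
\big\|\,\|Y\|\,\big\|_{L^{2m}}^2\le K_0\,\frac{t+m}d\sum_j\|\zeta_j\|^2
\]
for all $m\ge1$, with an absolute constant $K_0$.
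\end{lemma}
\begin{proof}
Assume $\sum_j\|\zeta_j\|^2=1$. Each $u_j$ can be multiplied by an independent random phase, so the terms of $Y$ are orthogonal in $L^2$. If $(v_l)$ is a fixed orthonormal basis of $E$, then $\E\,c(u_j)^*c(u_j)=\frac1N\sum_lc(v_l)^*c(v_l)$. By \eqref{eq:pauli}, $\E\|Y\|^2\le t/N$.

Again by \eqref{eq:pauli}, replacing $(u_j)$ by $(u_j')$ changes $Y$ by at most
\[
\sum_j\|u_j-u_j'\|\,\|\zeta_j\|\le\Big(\sum_j\|u_j-u_j'\|^2\Big)^{1/2}.
\]
So $\|Y\|$ is $1$-Lipschitz. Integrating the concentration inequality bounds its $L^{2m}$ norm by $\sqrt{t/N}+O(\sqrt{m/N})$.
\end{proof}

Let $\tau=\Lambda^i\otimes\Sym^a$. Choose disjoint sets $J_0,J_1,\dots,J_i\subset\{1,\dots,d\}$ with
\[
|J_0|=\lfloor d/4\rfloor\ge d/8,\qquad|J_t|=\lfloor d/(4i)\rfloor\ge d/(8i)\quad(t=1,\dots,i).
\]
Their union has at most $d/2$ elements. Consider the orthonormal vectors
\[
v_{\mathbf j,S}=(e_{j_1}\wedge\dots\wedge e_{j_i})\otimes e_S,\qquad\mathbf j=(j_1,\dots,j_i)\in J_1\times\dots\times J_i,
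\]
where $e_S$ runs over an orthonormal basis of $\Sym^a\C^{J_0}$. Let $P$ be the orthogonal projection onto their span. On this span the different factors involve disjoint sets of columns of $U$.

\begin{lemma}\label{L:sep}
For $1\le m\le d$ and every set $\cA$ of positive measure,
\[
\|\tau(\cA)P\|_F^2\le\PP(\cA)^{-1/m}\big(K_0(i+m)/d\big)^i.
\]
\end{lemma}
\begin{proof}
We may assume $\tau(\cA)P\ne0$. Put $Z=\tau(\cA)P/\|\tau(\cA)P\|_F$ and $F(U)=\tr(Z^*\tau(U))$. By H\"older's inequality,
\[
\|\tau(\cA)P\|_F=\E[F\mid\cA]\le\PP(\cA)^{-1/(2m)}\|F\|_{L^{2m}}.
\]
Let $u_1,\dots,u_d$ be the columns of $U$. Since $Z=ZP$,
\[
\overline{F(U)}=\sum_{\mathbf j}\langle u_{j_1}\wedge\dots\wedge u_{j_i},\zeta_{\mathbf j}\rangle,\qquad
\zeta_{\mathbf j}=\sum_S\big(I\otimes(\Sym^a(U)e_S)^*\big)Zv_{\mathbf j,S}\in\Lambda^i.
\]
The family $X_i=(\zeta_{\mathbf j})_{\mathbf j}$ depends only on the columns indexed by $J_0$. Each of its scalar coordinates is the complex conjugate of a function $\tr(Z_l^*\Sym^aU)$, and $\sum_l\|Z_l\|_F^2=\|Z\|_F^2=1$. The triangle inequality in $L^m$ and Lemma \ref{L:sym} give $\|\,\|X_i\|\,\|_{L^{2m}}^2\le1$.

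For $t=i,i-1,\dots,1$ define the family $X_{t-1}=(\zeta_{j_1\dots j_{t-1}})$ of vectors in $\Lambda^{t-1}$ by
\[
\zeta_{j_1\dots j_{t-1}}=\sum_{j\in J_t}c(u_j)\,\zeta_{j_1\dots j_{t-1}j}.
\]
Then $X_0$ is a scalar, and $|X_0|=|F|$. The family $X_t$ depends only on the columns indexed by $J_0\cup J_{t+1}\cup\dots\cup J_i$. Given these columns, $(u_j)_{j\in J_t}$ is part of a Haar random orthonormal basis of their orthogonal complement, which has dimension at least $d/2$. Apply Lemma \ref{L:wedge} conditionally, with $\mathcal H=\C^{J_1\times\dots\times J_{t-1}}$:
\[
\big\|\,\|X_{t-1}\|\,\big\|_{L^{2m}}^2\le K_0\,\frac{i+m}d\,\big\|\,\|X_t\|\,\big\|_{L^{2m}}^2.
\]
Multiplying these $i$ inequalities completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:level}]
It remains to remove $P$ by a random change of basis. Let $\rho=\rho_{(a,1^i)}$, and let $\Pi$ be the orthogonal projection onto the copy of $\rho$ in $\tau$.

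We first show that $\|\Pi v\|^2\ge1/(i+1)$ for each $v=v_{\mathbf j,S}$. Embed the space of $\tau$ isometrically in $(\C^d)^{\otimes(i+a)}$, and let $\mathrm{Alt}$ be the antisymmetrization over the first $i+1$ factors. It is an orthogonal projection that commutes with the group action. By (F4) it annihilates the other component $\rho_{(a+1,1^{i-1})}$ of $\tau$. Hence $\|\Pi v\|\ge\|\mathrm{Alt}\,v\|$.

The first $i$ factors of $v$ are antisymmetric and supported outside $J_0$, while the next factor is supported on $J_0$. So in $\langle v,\mathrm{Alt}\,v\rangle$ only the $i!$ permutations that fix position $i+1$ contribute, and each contributes $1/(i+1)!$. Thus $\|\mathrm{Alt}\,v\|^2=1/(i+1)$.

Now let $Q$ be Haar distributed and put $\bar P=\E\,\tau(Q)P\tau(Q)^*$. By Schur's lemma $\bar P$ is a nonnegative scalar on each of the two components of $\tau$. On $\rho$ this scalar is
\[
\frac{\tr(\Pi P)}{\dim\rho}\ge\frac1{i+1}\cdot\frac{\prod_{t=1}^i|J_t|}{\binom di}\cdot\frac{\binom{|J_0|+a-1}a}{\binom{d+a-1}a}\ge(16e)^{-i}\,8^{-a}.
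\]
Here we used $\binom di\le(ed/i)^i$ and $i+1\le2^i$. Since $\tau(\cA)$ commutes with $\Pi$,
\[
(16e)^{-i}8^{-a}\|\rho(\cA)\|_F^2\le\tr\big(\tau(\cA)\bar P\,\tau(\cA)^*\big)=\E_Q\|\tau(\cA Q)P\|_F^2.
\]
Every translate $\cA Q$ has the same measure as $\cA$. Lemma \ref{L:sep} therefore gives the theorem with $K=\max\{1,16eK_0\}$.
\end{proof}

\section{Conclusions}

We determined how many bits must pass between the two summands of a convex objective. In the strongly convex, smooth convex and Lipschitz settings, the answer is $n$ times the number of iterations of the corresponding accelerated or sliding method, until this product reaches $n^2$. The lower bounds do not depend on what the messages mean, so they apply to every type of oracle at once, and also to multi-pass streaming algorithms.

Three questions remain open. First, our factor $\ln(1/\eps)$ requires a failure probability polynomially small in $\eps$, or a guarantee in expectation. For a fixed failure probability we prove only $\Omega(n\min\{n,\sqrt\kappa\})$. Second, at the saturation level $n^2$ the lower and upper bounds still differ by logarithmic factors. Third, for an average of $m$ summands held by $m$ players, variance reduction suggests a cost of order $n\sqrt{m\kappa}$ in high dimension. Our argument uses two players and does not give the factor $\sqrt m$.

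\end{document}
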